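\documentclass[11pt,reqno]{article}
\usepackage[total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,indentfirst}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PRO}[THM]{Problem}
\newtheorem*{THMA}{Theorem 1.2}
\newtheorem*{THMB}{Theorem 1.3}
\newtheorem*{THMC}{Theorem 3.1}
\newcommand{\pf}{\noindent\textbf{Proof}.\quad}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\per}{per}

\begin{document}
\title{Computing the chromatic index in time $2^{O(n^{2-c})}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\emph{\textbf{Abstract}.}
Let $G$ be a simple graph on $n$ vertices. The known algorithms for the chromatic index of $G$ take time $2^{\Theta(n^2)}$ in the worst case, and it has been an open problem whether time $2^{o(n^2)}$ is possible. We give a deterministic algorithm that finds an optimal edge coloring in time $2^{O(n^{2-c})}$, where $c>0$ is an absolute constant. It rests on a converse of K\"onig's theorem: if $n$ is large and $G$ has an edge $k$-coloring, then $G$ decomposes into $O(n^{1-c})$ bipartite graphs whose maximum degrees add up to at most $k$.

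\section{Introduction}

Graphs are finite and simple unless they are called multigraphs. For a graph $G$, we write $V(G)$, $E(G)$, $e(G)$ and $\Delta(G)$ for its vertex set, edge set, number of edges and maximum degree. The neighborhood and the degree of a vertex $v$ are $N_G(v)$ and $d_G(v)$. For $F\subseteq E(G)$, the number of edges of $F$ at $v$ is $d_F(v)$. A \emph{decomposition} of $G$ is a family of spanning subgraphs whose edge sets partition $E(G)$.

For integers $p$ and $q$, the set of integers from $p$ to $q$ is written $[p,q]$. An \emph{edge $k$-coloring} of $G$ assigns colors from $[1,k]$ to the edges so that each color class is a matching. The least $k$ for which one exists is the \emph{chromatic index} $\chi'(G)$. A graph is \emph{1-factorable} if it decomposes into perfect matchings.

By a theorem of Vizing~\cite{Vizing} and Gupta~\cite{Gupta}, $\chi'(G)$ equals $\Delta(G)$ or $\Delta(G)+1$, and a coloring with $\Delta(G)+1$ colors can be found in polynomial time~\cite{MG}. Holyer~\cite{Holyer} proved that deciding between the two values is NP-complete, so one looks for the fastest exponential algorithm. Most classical graph problems can be solved in time $2^{O(n\log n)}$ on $n$-vertex graphs. Edge coloring is a well-known exception, and the following question is discussed as a notorious open problem by Kowalik and Soca{\l}a~\cite{KS}.

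\begin{PRO}\label{problem}
Can the chromatic index of an $n$-vertex graph be computed in time $2^{o(n^2)}$?
\end{PRO}

Applied to the line graph, the algorithm of Bj\"orklund, Husfeldt and Koivisto~\cite{BHK} takes time $2^{e(G)}n^{O(1)}$. Bj\"orklund, Husfeldt, Kaski and Koivisto~\cite{BHKK} obtained $2^{e(G)-n/2}n^{O(1)}$ for regular graphs, and Akmal and Koana~\cite{AK} obtained $2^{e(G)-3n/5}n^{O(1)}$ in general, both with randomized algorithms. For dense graphs all these bounds are $2^{\Theta(n^2)}$. Kowalik and Soca{\l}a~\cite{KS} showed that, under the Exponential Time Hypothesis, \emph{list} edge coloring of simple graphs cannot be solved in time $2^{o(n^2)}$. A positive answer to Problem~\ref{problem} must therefore use a property that the list version lacks.

Work on the Overfull Conjecture gives polynomial time algorithms for some dense graphs. Plantholt and Shan~\cite{PS} treated graphs of even order whose minimum degree exceeds $n/2$ by a linear amount, and Shan~\cite{Shan} treated odd order. Chen, McDonald and Shan~\cite{CMS} replaced the minimum degree by the maximum degree. Chen, Folz and Shan~\cite{CFS} reached $\Delta(G)\ge 2\lfloor (n-1)/8\rfloor$ and showed that the overfull criterion fails below this bound. These results leave the worst case unchanged, since a graph with $\Delta(G)=n/10$ can still have $\Theta(n^2)$ edges.

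We answer Problem~\ref{problem} affirmatively, with a polynomial saving in the exponent. As far as we know, no such bound was available before. Throughout the paper,
$$\ve=10^{-5}.$$

\begin{THM}\label{thm:alg}
There is a deterministic algorithm that, given a graph $G$ on $n$ vertices, finds an edge $\chi'(G)$-coloring of $G$ in time $2^{O(n^{2-\ve}\log n)}$. For any given $k$, a largest edge $k$-colorable subgraph of $G$ can be found within the same time bound.
\end{THM}

If $G$ decomposes into bipartite graphs whose maximum degrees add up to at most $k$, then $\chi'(G)\le k$ by K\"onig's theorem. Conversely, the color classes of an edge $k$-coloring form such a decomposition, but it may have linearly many members. Our main work is to show that far fewer are enough.

\begin{THM}\label{thm:dec}
There exists $n_0$ such that the following holds. If a graph $G$ on $n\ge n_0$ vertices has an edge $k$-coloring, then $G$ decomposes into bipartite graphs $G_1,\ldots,G_t$ with
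$$t\le 4n^{1-\ve}\qquad\text{and}\qquad \Delta(G_1)+\cdots+\Delta(G_t)\le k.$$
\end{THM}

We have not tried to optimize $\ve$, and we do not know whether time $2^{O(n\log n)}$ is possible.

The proof builds on the method of Shan~\cite{Shan} and of Plantholt and Shan~\cite{PS}, which has its roots in work of Perkovi\'c and Reed~\cite{PR}. There, the vertex set is halved so that prescribed pairs are split, the defects are removed by exchanging short alternating paths, and K\"onig's theorem finishes the coloring. We use many such bipartitions at once, as Ferber and Jain~\cite{FJ} did for pseudorandom graphs, and we exchange paths between two bipartite graphs instead of between a color class and the uncolored edges. Parts joined by many walks of a fixed length are also used in~\cite{CFS}. The new difficulty is that an arbitrary graph may have many sparse cuts, each restricting how the colors can cross it. We do not classify these restrictions. Instead, we read off a solution to all of them from the given coloring, and then make that solution highly repetitive.

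Section~2 collects the tools. In Section~3 we deduce Theorems~\ref{thm:alg} and~\ref{thm:dec} from Theorem~\ref{thm:reg}, a statement about regular graphs. Section~4 contains the proof of Theorem~\ref{thm:reg}.

\section{Notation and preliminaries}

We write $a=b\pm c$ for $|a-b|\le c$. Logarithms are natural unless a base is shown. A walk may repeat vertices and edges.

\subsection{Results on matchings, sunflowers, and random choices}

\begin{THM}[\cite{Konig}]\label{konig}
A bipartite graph $G$ has an edge $\Delta(G)$-coloring, and one can be found in polynomial time.
\end{THM}

\begin{THM}[\cite{Dirac}]\label{dirac}
A graph on $n\ge3$ vertices with minimum degree at least $n/2$ has a hamiltonian cycle.
\end{THM}

Distinct sets form a \emph{sunflower} if all their pairwise intersections are equal. The \emph{petals} are what remains of the sets when this common intersection is removed.

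\begin{THM}[\cite{ER}]\label{sunflower}
Among more than $u!(R-1)^u$ distinct sets of size $u$, some $R$ form a sunflower.
\end{THM}

\begin{THM}[\cite{McD}]\label{mcd}
Let $f$ be a function of independent random variables, and suppose that changing the $i$th variable changes $f$ by at most $c_i$. Then
$\Pr(|f-\mathbb{E}f|\ge\lambda)\le2\exp(-2\lambda^2/\sum_i c_i^2)$ for all $\lambda>0$.
\end{THM}

We also use Hoeffding's bound~\cite{Hoeffding}: a hypergeometric variable counting successes in $h$ draws differs from its mean by $\lambda$ or more with probability at most $2\exp(-2\lambda^2/h)$.

\begin{THM}[\cite{Egorychev,Falikman}]\label{vdw}
An $M\times M$ doubly stochastic matrix has permanent at least $M!/M^M$.
\end{THM}

The following consequence is known; compare Gurvits~\cite{Gurvits}.

\begin{LEM}\label{lem:quota}
Suppose that each of $M\ge1$ objects independently chooses one of $h$ options, and that for each $i\in[1,h]$ the expected number $\mu_i$ of objects choosing option $i$ is an integer. Then, with probability at least $(3\sqrt M)^{-h}$, every option $i$ is chosen exactly $\mu_i$ times.
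\end{LEM}

\pf We may assume that all $\mu_i$ are positive. Let $x_{ai}$ be the probability that object $a$ chooses option $i$. Form a matrix $Y$ with $\mu_i$ copies of the column $(x_{ai}/\mu_i)_a$ for each $i$. It is doubly stochastic, and the probability in question equals $\per(Y)\prod_i\mu_i^{\mu_i}/\mu_i!$. Theorem~\ref{vdw} gives $\per(Y)\ge e^{-M}$. The lemma follows from $\mu!\le e\sqrt\mu\,(\mu/e)^\mu$ and $\sum_i\mu_i=M$. \qed

\subsection{Results on vertex partitions and patterns}

The first lemma is an application of dependent random choice; see~\cite{FS}.

\begin{LEM}\label{lem:classes}
Let $m\ge10^6$, and let $G$ be a $d$-regular graph on $n$ vertices with $d\ge n/m$. Then $V(G)$ can be partitioned into at most $4m^2$ sets, each of size at least $n/(4m^2)$, such that
\begin{enumerate}[(i)]
\item every vertex starts at least $n^2/m^5$ walks of length $2$ that end in its own set; and
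\item any two vertices of the same set are joined by at least $n^7/m^{17}$ walks of length $8$.
\end{enumerate}
\end{LEM}

\pf Let $\theta=d^2/(200n)$. Call an ordered pair of vertices \emph{weak} if they have fewer than $\theta$ common neighbors. Let $Y$ be any set of at least $d/2$ vertices, choose a vertex $z$ uniformly at random, and let $W'=N_G(z)\cap Y$. If $\beta$ is the number of weak pairs in $W'$, then
$$\mathbb{E}|W'|^2\ge(|Y|d/n)^2\qquad\text{and}\qquad \mathbb{E}\beta\le|Y|^2\theta/n=(|Y|d/n)^2/200.$$
So some $z$ satisfies $|W'|^2-100\beta\ge(|Y|d/n)^2/2$. For this $z$ we have $|W'|\ge n/(3m^2)$ and $\beta\le|W'|^2/100$.

Let $W$ consist of the vertices of $W'$ that form a weak pair with at most $|W'|/10$ vertices of $W'$. Then $|W|\ge0.9|W'|\ge n/(4m^2)$. Each vertex of $W$ starts at least $0.8|W'|\theta\ge n^2/m^5$ walks of length $2$ that end in $W$. Any two vertices of $W$, distinct or not, are joined by at least $0.8|W'|\theta^2\ge n^3/m^7$ walks of length $4$.

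Choose disjoint sets $W_1,\ldots,W_q$ in this way until fewer than $d/2$ vertices remain. Then $q\le4m^2$. Let $v$ be a remaining vertex. At most $d^2/2$ of the $d^2$ walks of length $2$ from $v$ end in a remaining vertex. Hence at least $d^2/(2q)\ge n^2/m^5$ of them end in a single $W_i$, and we place $v$ in the set containing $W_i$. This gives (i). For (ii), concatenate a walk of length $2$ into $W_i$, a walk of length $4$ between vertices of $W_i$, and a walk of length $2$ out of $W_i$. \qed

\medskip
Let $\PP$ be a partition of an $n$-element vertex set into \emph{classes}. A \emph{pattern} is a vector $\kappa$ of nonnegative integers, indexed by the unordered pairs $CC'$ of classes (with $C=C'$ allowed), such that
$$2\kappa_{CC}+\sum_{C'\ne C}\kappa_{CC'}=|C|\qquad\text{for every }C\in\PP.$$
Every perfect matching has a pattern, obtained by counting its edges between each pair of classes. The next lemma finds equal subset sums by means of sunflowers, an idea of Erd\H{o}s and S\'ark\"ozy~\cite{ES}. A related pigeonhole argument appears in~\cite{EiS}.

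\begin{LEM}\label{lem:repeat}
Suppose that patterns have at most $B$ coordinates, that $u=\lceil2B\log_2n\rceil<n$, and that $R\ge2$ is an integer. From any family of perfect matchings one can discard at most $2u^2R$ members so that, for some $P\ge0$ and some patterns $\kappa^1,\ldots,\kappa^P$, exactly $RP$ members remain and their patterns add up to $R(\kappa^1+\cdots+\kappa^P)$.
\end{LEM}

\pf Suppose that the family has more than $2u^2R$ members. Then it has more than $(2uR)^u$ subfamilies of size $u$. The sum of the patterns in such a subfamily takes at most $n^{2B}\le2^u$ values. So more than $(uR)^u$ subfamilies have the same sum, and by Theorem~\ref{sunflower} some $R$ of them form a sunflower. Its petals are disjoint and nonempty, and they have equal sizes and equal sums. Record the patterns of the members of one petal, and remove all $R$ petals from the family. Repeat this until at most $2u^2R$ members are left, and discard those. \qed

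\begin{LEM}\label{lem:balance}
Any patterns $\kappa^1,\ldots,\kappa^P$ can be replaced by $P$ patterns with the same sum, any two of which differ by at most $2$ in each coordinate.
\end{LEM}

\pf Among all lists of $P$ patterns with the given sum, take one minimizing $\sum_g\|\kappa^g\|_2^2$. Suppose that it contains $\kappa$ and $\kappa'$ such that $z=\kappa-\kappa'$ has $|z_b|\ge3$ for some $b$. Form a multigraph with loops on $\PP$ by taking $|z_a|$ copies of each pair $a$, red if $z_a>0$ and blue if $z_a<0$. The red and blue degrees agree at every class, so the edges can be partitioned into closed trails that alternate in color. Choose such a partition with as many trails as possible.

No trail visits a class three times. Otherwise two of these visits would leave the class in the same color, and the trail would split into two alternating closed trails. Each visit uses one red and one blue edge end, so a trail uses at most two copies of any pair.

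Take a trail that uses $b$. Let $w_a$ be the number of copies of $a$ in it, taken with the sign of $z_a$. Then $\kappa-w$ and $\kappa'+w$ are patterns. Putting them in place of $\kappa$ and $\kappa'$ lowers the sum of squares by $2\sum_aw_a(z_a-w_a)$. Every term of this sum is nonnegative, and the term for $b$ is positive. This contradicts minimality. \qed

\begin{LEM}\label{lem:orient}
Fix a direction for each pair of classes. Every pattern $\kappa$ can be written as $\kappa^{\rightarrow}+\kappa^{\leftarrow}$, where the two vectors have nonnegative integer entries and differ by at most $1$ in each coordinate, so that the following holds. In the digraph on $\PP$ with $\kappa_b^{\rightarrow}$ arcs along and $\kappa_b^{\leftarrow}$ arcs against the direction of each pair $b$, the outdegree and indegree of every class differ by at most $1$.
\end{LEM}

\pf Give each pair $b$ first $\lfloor\kappa_b/2\rfloor$ arcs in each direction. At most one edge of each pair is left. Join a new vertex to the classes of odd degree in the multigraph of these edges, and orient every component along an Euler tour. \qed

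\section{Proof of Theorems~\ref{thm:alg} and~\ref{thm:dec}}

Both theorems follow from the next one, whose proof occupies Section~4.

\begin{THM}\label{thm:reg}
There exists $n_0$ such that the following holds. Let $G$ be a 1-factorable $d$-regular graph on $n\ge n_0$ vertices with $d\ge n^{1-\ve}$. Then $G$ decomposes into at most $n^{1-\ve}$ regular bipartite graphs.
\end{THM}

\begin{THMB}
There exists $n_0$ such that the following holds. If a graph $G$ on $n\ge n_0$ vertices has an edge $k$-coloring, then $G$ decomposes into bipartite graphs $G_1,\ldots,G_t$ with $t\le4n^{1-\ve}$ and $\Delta(G_1)+\cdots+\Delta(G_t)\le k$.
\end{THMB}

\pf Since $\chi'(G)\le n$, we may assume that $k\le n$. If $k<(4n)^{1-\ve}$, the color classes form the required decomposition. So assume that $k\ge(4n)^{1-\ve}$.

Add a set $U$ of $3n$ new vertices. Taking the colors in turn, we extend each color class to a perfect matching of $V(G)\cup U$ while keeping the graph simple. When a color $\alpha$ is treated, each vertex not yet covered by $\alpha$ has degree at most $k-1\le n-1$. We can therefore greedily join the vertices of $G$ that miss $\alpha$ to distinct nonneighbors in $U$. The set $U'$ of unused vertices of $U$ has even size, and $|U'|\ge2n$. Each of its vertices has at least $|U'|-n\ge|U'|/2$ nonneighbors in $U'$. By Theorem~\ref{dirac}, $U'$ has a perfect matching consisting of new edges, which completes the class of $\alpha$.

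We obtain a 1-factorable $k$-regular graph on $4n$ vertices that contains $G$. By Theorem~\ref{thm:reg}, it decomposes into at most $(4n)^{1-\ve}$ regular bipartite graphs, and their degrees add up to $k$. Their restrictions to $G$ are as required. \qed

\begin{THMA}
There is a deterministic algorithm that, given a graph $G$ on $n$ vertices, finds an edge $\chi'(G)$-coloring of $G$ in time $2^{O(n^{2-\ve}\log n)}$. For any given $k$, a largest edge $k$-colorable subgraph of $G$ can be found within the same time bound.
\end{THMA}

\pf We prove the second statement first. We may assume that $n\ge n_0$ and $k\le n$. Let $t=\lfloor4n^{1-\ve}\rfloor$. The algorithm runs through all choices of bipartitions $(A_1,B_1),\ldots,(A_t,B_t)$ of $V(G)$ and of nonnegative integers $r_1,\ldots,r_t$ with sum at most $k$. There are at most $2^{nt}(n+1)^t$ choices. For each of them, it finds edge-disjoint subgraphs $G_1,\ldots,G_t$ of $G$ with as many edges as possible in total, subject to $\Delta(G_j)\le r_j$ and to every edge of $G_j$ joining $A_j$ to $B_j$.

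This is done by dynamic programming. The edges are processed one at a time, and each is either skipped or given to an index $j$ whose bipartition separates its ends. The state is the table of degrees $d_{G_j}(v)$, and states with some $d_{G_j}(v)>r_j$ are dropped. The state determines both the number of edges used and the possible continuations, so we keep one assignment for each reachable state. There are at most $(n+1)^{nt}$ states. Hence the total time is $2^{O(nt\log n)}$.

By Theorem~\ref{konig}, every solution found can be edge colored with $\sum_jr_j\le k$ colors in polynomial time. By Theorem~\ref{thm:dec}, every edge $k$-colorable spanning subgraph of $G$ is a feasible solution for some choice. So the best solution is a largest edge $k$-colorable subgraph.

For the first statement, take $k=\Delta(G)$. If some edge is left uncolored, then $\chi'(G)=\Delta(G)+1$, and we use the algorithm of~\cite{MG}. \qed

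\section{Proof of Theorem~\ref{thm:reg}}

\begin{THMC}
There exists $n_0$ such that the following holds. Let $G$ be a 1-factorable $d$-regular graph on $n\ge n_0$ vertices with $d\ge n^{1-\ve}$. Then $G$ decomposes into at most $n^{1-\ve}$ regular bipartite graphs.
\end{THMC}

\pf We take $n$ large enough for all estimates below. Fix a decomposition of $G$ into perfect matchings. Let $m=n^{\ve}$, let $s$ be the even integer with $m\le s<m+2$, and let
$$r=\lfloor n/m^{112}\rfloor,\qquad R=rs.$$
Note that $d\ge n/m$, that $m^{1000}=n^{0.01}$, and that $\log n=m^{o(1)}$.

We will set aside a few of the perfect matchings and decompose the rest of $G$ into $r$-regular bipartite graphs. Here is an outline.

\begin{enumerate}[Step 1.]
\item We choose a partition $\PP$ of $V(G)$ and set aside at most $2n/m^{19}$ matchings. The remaining graph $G'$ is regular of degree $RP$ for some integer $P$. The numbers of its edges between the classes are $R$ times the entries of a sum of $P$ nearly equal patterns.
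\item For each of these patterns we choose $s$ bipartitions of $V(G)$, which gives $t=Ps$ bipartitions in all. We share every edge of $G'$ fractionally among the bipartitions that separate its ends.
\item We round the shares to obtain bipartite graphs $G_1,\ldots,G_t$. All their degrees are close to $r$, and the average degree over each side of each class is exactly $r$.
\item We exchange alternating paths of lengths $2$ and $8$ to make every $G_j$ regular.
\end{enumerate}

\begin{center}
Step 1: Choosing the classes and the patterns
\end{center}

Start with the partition from Lemma~\ref{lem:classes}. Divide each of its sets into pairs, and call the two vertices of a pair \emph{partners}. If a vertex is left over, remove it from its set and make it a \emph{singleton class}. The other classes and their vertices are called \emph{ordinary}. A \emph{bundle} is the set of all edges between two given classes, or inside one class, that lie in matchings not yet set aside. We identify a bundle with its pair of classes, and call it \emph{ordinary} if both classes are ordinary. Now run the following procedure.
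\begin{enumerate}[(a)]
\item Apply Lemma~\ref{lem:repeat} to the current partition and the matchings not yet set aside. Set aside the discarded matchings.
\item If there are an ordinary bundle $b$ and a vertex $v$ with $d_b(v)>|b|/m^{13}$, then turn $v$ and its partner into two singleton classes and return to (a). Otherwise stop.
\end{enumerate}

There are at most $16m^4$ ordinary bundles, and none of them ever grows. Each use of (b) multiplies the size of one of them by a factor below $1-m^{-13}$. So (b) returns to (a) at most $16m^4(2m^{13}\log n+1)\le m^{18}/4$ times, and there are always at most $m^{18}$ classes. We may thus take $B=m^{36}$ in Lemma~\ref{lem:repeat}, which gives $u\le m^{37}$. The number $D$ of matchings set aside satisfies
\begin{equation}\label{eq:D}
D\le\tfrac12m^{18}\cdot2m^{74}R\le2n/m^{19}.
\end{equation}

Let $\PP$ be the final partition, and let $G'$ be the union of the remaining matchings. From now on, bundles refer to $\PP$ and $G'$. The graph $G'$ is regular of degree $d'=RP\ge n/(2m)$. By the last use of (a) and Lemma~\ref{lem:balance}, there are patterns $\kappa^1,\ldots,\kappa^P$ such that
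\begin{equation}\label{eq:patterns}
|b|=R\sum_{g=1}^P\kappa^g_b\qquad\text{and}\qquad\kappa^g_b=\frac{|b|}{d'}\pm2
\end{equation}
for every bundle $b$ and every $g\in[1,P]$. In particular, a nonempty bundle has at least $R$ edges, so every edge of $G'$ has an ordinary end.

For a nonempty bundle $b$, let $\lambda_b$ be the maximum of $d_b(v)/|b|$ over all ordinary vertices $v$, and put $\eta_b=\sqrt{\lambda_b}\log n$. If $b$ is ordinary, then $\lambda_b\le m^{-13}$ because the procedure stopped. Otherwise $\lambda_b=1/|b|\le1/R$. In both cases,
\begin{equation}\label{eq:lambda}
\lambda_b\le m^{-13}\qquad\text{and}\qquad\eta_b\le m^{-6.5}\log n.
\end{equation}

Call a bundle and its edges \emph{big} if the bundle has at least $n^{1.05}$ edges, and \emph{small} otherwise. Big bundles are ordinary. There are at most $m^{36}n^{1.05}$ small edges. Let $X$ be the set of vertices incident with more than $n^{0.95}$ small edges. Then $X$ contains all vertices in singleton classes, and
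$$|X|\le2m^{36}n^{0.1}\le n^{0.11}.$$
We next single out the subgraphs that will be used in Step 4.

\medskip
\noindent\emph{Fans.} Let $v\in X$ lie in an ordinary class $C$. Let $N^*(v)$ be the set of vertices $w\in N_{G'}(v)\setminus X$ that have at least $n/m^6$ neighbors in $C\setminus X$ in the graph $G'$. Consider the walks given by Lemma~\ref{lem:classes}(i) for $v$. At most $2Dn$ of them leave $G'$, and at most $2|X|n$ meet $X$ after their first vertex. Of the others, at most $n^2/m^6$ have their middle vertex outside $N^*(v)$. Hence $|N^*(v)|\ge n/m^6$. If $w\in N^*(v)$, then the bundle between $C$ and the class of $w$ is big, since $w\notin X$.

By a \emph{fan} we mean the set of edges from such a vertex $v$ to $N^*(v)$, or the set of edges of $G'$ from a vertex $w\in N^*(v)$ to $C\setminus X$. There are at most $n^2$ fans, and each consists of at least $n/m^6$ big edges.

\medskip
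\noindent\emph{Clean paths.} Let $v,v'\notin X$ be distinct vertices of the same class that are not partners. A path of length $8$ from $v$ to $v'$ in $G'$ is \emph{clean} if its edges are big, it avoids $X$, and no two of its vertices are partners. Among the walks of length $8$ from $v$ to $v'$ in $G$, at most $8Dn^6$ leave $G'$. At most $2n^{6.95}+12m^{36}n^{6.05}$ use a small edge, at most $7|X|n^6$ meet $X$, and $O(n^6)$ repeat a vertex or contain two partners. By Lemma~\ref{lem:classes}(ii) and~\eqref{eq:D}, there are at least $n^7/(2m^{17})$ clean paths from $v$ to $v'$.

\begin{center}
Step 2: Choosing the bipartitions and sharing the edges
\end{center}

Let $t=Ps$. Then $tr=d'$ and $t\le2m^{112}$. Divide $[1,t]$ into sets $J_1,\ldots,J_P$ of size $s$. Fix a direction for each pair of classes and direct the edges of $G'$ accordingly, with edges inside a class directed arbitrarily. Write $\kappa^g=\kappa^{g,\rightarrow}+\kappa^{g,\leftarrow}$ as in Lemma~\ref{lem:orient}, and let $\Gamma_g$ be the resulting digraph on $\PP$.

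We define signs $\sigma_j:V(G)\to\{+,-\}$ for $j\in[1,t]$. A singleton class $\{v\}$ is incident with exactly one arc of $\Gamma_g$. For all $j\in J_g$, let $\sigma_j(v)=+$ if $\{v\}$ is the tail of this arc, and $\sigma_j(v)=-$ otherwise. For each pair of partners $v,v'$ and each $g$, independently choose $(\sigma_j(v))_{j\in J_g}$ uniformly among the vectors with exactly $s/2$ plus signs, and give $v'$ the opposite signs. An ordinary class has even size, so its outdegree and indegree in $\Gamma_g$ are equal. Therefore:
\begin{equation}\label{eq:sides}
\begin{array}{c}
\text{for $j\in J_g$, the numbers of plus and minus vertices of $\sigma_j$ in a class}\\
\text{are the outdegree and the indegree of that class in $\Gamma_g$.}
\end{array}
\end{equation}

An edge directed from $v$ to $w$ has \emph{type $\rightarrow$ at $j$} if $(\sigma_j(v),\sigma_j(w))=(+,-)$, and \emph{type $\leftarrow$ at $j$} if $(\sigma_j(v),\sigma_j(w))=(-,+)$. In either case it \emph{crosses} $j$.

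Let $b$ be a nonempty bundle, $g\in[1,P]$ and $o\in\{\rightarrow,\leftarrow\}$. Call $(b,g,o)$ \emph{active} if $b$ is ordinary or $\kappa_b^{g,o}>0$. For an active triple and $e\in b$, let $s_e=s_e(g,o)$ be the number of $j\in J_g$ at which $e$ has type $o$. For $j\in J_g$, define
$$y_o(e,j)=\begin{cases}1/\max\{s_e,s/5\}&\text{if $e$ has type $o$ at $j$,}\\0&\text{otherwise.}\end{cases}$$
We claim that the signs can be chosen with the following properties. In P1--P3, the triple $(b,g,o)$ is any active triple.
\begin{enumerate}[P1.]
\item For all $e\in b$, we have $s/5\le s_e\le s/2$.
\item For all $j\in J_g$, we have $\sum_{e\in b}y_o(e,j)=(1\pm2\eta_b)|b|/s$. For all distinct $i,j\in J_g$, at least $|b|/20$ edges of $b$ have type $o$ at both $i$ and $j$.
\item Suppose that $b$ is ordinary, $v$ is a vertex and $j\in J_g$. Let $F$ be the set of edges $vw\in b$, with $w$ not the partner of $v$, for which $\sigma_j(v)$ is the sign that type $o$ requires. Then $\sum_{e\in F}y_o(e,j)=2|F|/s\pm n^{0.6}$.
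\item For all distinct $i,j$, at least a sixth of the edges of every fan cross both $i$ and $j$.
\item Let $i\ne j$, and let $v,v'\notin X$ be distinct vertices of one class on which $\sigma_i$ agrees and $\sigma_j$ agrees. Then at least $n^7/m^{18}$ clean paths from $v$ to $v'$ have all their edges crossing both $i$ and $j$.
\item For every ordinary class and any three distinct indices, each of the eight combinations of signs occurs on at least $n/(100m^2)$ vertices of the class outside $X$.
\end{enumerate}

There are polynomially many conditions, so it suffices to show that each fails with probability $n^{-\omega(1)}$. We regard all choices made for one pair of partners as a single random variable. An ordinary vertex takes prescribed signs at $h\le3$ given indices with probability $2^{-h}+O(1/s)$.

If the ends of $e$ are partners, or if one of them forms a singleton class, then $s_e=s/2$. Otherwise $s_e$ is hypergeometric with mean $s/4$ and is at most $s/2$, even after conditioning on the signs of one end. So P1 fails with probability $e^{-\Omega(s)}$.

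By symmetry among the indices of $J_g$, the mean of $y_o(e,j)$ is $(1-e^{-\Omega(s)})/s$. Changing the variable of a pair $v,v'$ changes the sum in P2 by at most $5(d_b(v)+d_b(v'))/s$. The squares of these bounds add up to at most $100\lambda_b|b|^2/s^2$. By Theorem~\ref{mcd}, the first part of P2 fails with probability $e^{-\Omega(\log^2n)}$. An edge of $b$ has type $o$ at both $i$ and $j$ with probability at least $1/17$. In the same way, the second part fails with probability $e^{-\Omega(1/\lambda_b)}$.

For P3, condition on the variable of $v$. By symmetry among the $s/2$ indices of $J_g$ at which $v$ has sign $\sigma_j(v)$, each term has mean $(1-e^{-\Omega(s)})2/s$. Every other variable affects at most two terms, so Theorem~\ref{mcd} applies. Properties P4 and P6 follow likewise. For P4 we condition on the variable of the center of the fan, and for P6 we use that an ordinary class has at least $n/(4m^2)-|X|$ vertices outside $X$.

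For P5, condition on the variables of $v$ and $v'$. A clean path has the required property if its seven inner vertices take prescribed signs at $i$ and $j$. This has probability at least $5^{-7}$. Each variable affects at most $14n^6$ paths, so P5 fails with probability $\exp(-\Omega(n/m^{34}))$. This proves the claim, and we fix signs satisfying P1--P6.

\medskip
We now correct the numbers $y_o(e,j)$ so that the sums in P2 become exact. Fix an active triple $(b,g,o)$, and put $\delta_j=\sum_{e\in b}y_o(e,j)-|b|/s$ for $j\in J_g$. By P1, we have $\sum_{j\in J_g}y_o(e,j)=1$ for every $e\in b$, and hence $\sum_j\delta_j=0$. For each unordered pair $\{i,j\}\subseteq J_g$, move a total weight of $(\delta_j-\delta_i)/s$ from $j$ to $i$, spread equally over the edges of $b$ that have type $o$ at both indices. Call the new numbers $y'_o(e,j)$. By P2, each number changes by at most $80\eta_b/s$. Only nonzero numbers change, and these are at least $2/s$. Thus
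\begin{equation}\label{eq:yprime}
y'_o(e,j)=(1\pm40\eta_b)\,y_o(e,j),\qquad\sum_{j\in J_g}y'_o(e,j)=1,\qquad\sum_{e\in b}y'_o(e,j)=\frac{|b|}{s}.
\end{equation}

Put $\pi(b,g,o)=R\kappa_b^{g,o}/|b|$. By~\eqref{eq:patterns} and Lemma~\ref{lem:orient},
\begin{equation}\label{eq:pi}
\sum_{g,o}\pi(b,g,o)=1\qquad\text{and}\qquad\pi(b,g,o)=\frac1{2P}\pm\frac{2R}{|b|}.
\end{equation}
For $e\in b$ and $j\in J_g$, define the \emph{share} $x(e,j)=\pi(b,g,o)\,y'_o(e,j)$ if $e$ has type $o$ at $j$ and $(b,g,o)$ is active. In all other cases let $x(e,j)=0$. By~\eqref{eq:yprime} and~\eqref{eq:pi}, the shares have the following properties.
\begin{enumerate}[S2.1]
\item They are nonnegative, and $\sum_jx(e,j)=1$ for every edge $e$ of $G'$.
\item For $j\in J_g$, the sum of $x(e,j)$ over the edges $e\in b$ of type $o$ at $j$ is the integer $r\kappa_b^{g,o}$.
\item If a big edge $e$ crosses $j$, then $x(e,j)\ge1/(2t)$.
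\end{enumerate}
For S2.3, note that $2R/|b|\le2n^{-0.05}/P$ when $b$ is big, and that nonzero values of $y_o$ are at least $2/s$.

Finally we estimate the total share of $j$ at an ordinary vertex $v$. At most $m^{19}$ edges join $v$ to its partner or to a singleton class. The other edges at $v$ are divided among at most $8m^2$ sets $F$ as in P3, one for each $b$ and $o$. Such a set contributes
$$\pi(b,g,o)(1\pm40\eta_b)\left(\frac{2|F|}{s}\pm n^{0.6}\right).$$
Using~\eqref{eq:pi}, $\pi(b,g,o)\le1$ and $d'/t=r$, we obtain
\begin{equation}\label{eq:load}
\Bigl|\sum_{e\ni v}x(e,j)-r\Bigr|\le\sum_bd_b(v)\left(\frac{40\eta_b}{t}+\frac{5r}{|b|}\right)+n^{0.7},
\end{equation}
where $b$ runs over the at most $4m^2$ ordinary bundles with an edge at $v$. By~\eqref{eq:lambda}, the right side of~\eqref{eq:load} is at most
$$40rm^{-6.5}\log n+20rm^{-11}+n^{0.7}\le r/m^{6.3}.$$
If $v\notin X$, a better bound holds. Since $|b|\ge rs$, the factor in parentheses is less than $1$, so the small bundles contribute at most $n^{0.95}$. A big bundle has $\lambda_b\le n^{-0.05}$, so the big bundles contribute at most $40rn^{-0.025}\log n+20m^2rn^{-0.05}$. Hence the right side of~\eqref{eq:load} is at most $n^{0.975}/2$ for $v\notin X$.

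\begin{center}
Step 3: Rounding the shares
\end{center}

Independently for each edge $e$ of $G'$, put $e$ into $G_j$ with probability $x(e,j)$. Every edge of $G_j$ crosses $j$, so $G_j$ is bipartite. Define the \emph{excess} $\ex_j(v)=d_{G_j}(v)-r$. Since $d'=tr$, we have $\sum_j\ex_j(v)=0$ for every $v$.

For $i\ne j$, call a path of even length \emph{$(j,i)$-alternating} if all its edges cross both $j$ and $i$, and they lie alternately in $G_j$ and $G_i$, starting with $G_j$. We claim that the following conditions hold together with positive probability.
\begin{enumerate}[S3.1]
\item For every class $C$, index $j$ and sign $\tau$, the sum of $\ex_j(v)$ over the vertices $v\in C$ with $\sigma_j(v)=\tau$ is zero.
\item We have $|\ex_j(v)|\le r/m^{6.2}$ for every ordinary $v$, and $|\ex_j(v)|\le n^{0.975}$ for every $v\notin X$.
\item For all $i\ne j$, every fan has at least $r/m^{6.1}$ edges that lie in $G_j$ and cross $i$.
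\item For all $i,j,v,v'$ as in P5, at least $n^{6.99}$ paths of length $8$ from $v$ to $v'$ are $(j,i)$-alternating.
\end{enumerate}

We first bound the probability that one of S3.2--S3.4 fails, using Theorem~\ref{mcd}. A degree in $G_j$ differs from its mean by more than $n^{0.6}$ with probability $e^{-\Omega(n^{0.2})}$. Together with the estimates after~\eqref{eq:load}, this takes care of S3.2. By P4 and S2.3, the count in S3.3 has mean at least $n/(12tm^6)\ge2r/m^{6.1}\ge n^{0.99}$, and it depends on at most $n$ edges.

For S3.4, we count only the paths given by P5. By S2.3, the expected number of them that are $(j,i)$-alternating is at least
$$\frac{n^7}{m^{18}(2t)^8}\ge\frac{n^7}{m^{915}}\ge2n^{6.99}.$$
An edge at $v$ or $v'$ lies on at most $n^6$ of the paths, and any other edge lies on at most $12n^5$. The squares of these bounds add up to $O(n^{13})$, so the failure probability is $e^{-\Omega(n^{0.98})}$. In total, one of S3.2--S3.4 fails with probability at most $e^{-n^{0.1}}$.

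Now regard an edge $e\in b$ that is put into $G_j$, and has type $o$ at $j$, as choosing the option $(b,j,o)$. There are at most $2m^{36}t\le4m^{148}$ options. By S2.2 and Lemma~\ref{lem:quota}, with probability at least
$$(3n)^{-4m^{148}}>e^{-n^{0.1}},$$
every option $(b,j,o)$ with $j\in J_g$ is chosen exactly $r\kappa_b^{g,o}$ times. In that event, the degrees in $G_j$ of the plus vertices of a class add up to $r$ times its outdegree in $\Gamma_g$. The same is true for the minus vertices and the indegree. By~\eqref{eq:sides}, this gives S3.1.

The claim follows, and we fix an outcome satisfying S3.1--S3.4. By S3.1, the vertex of a singleton class has all its excesses equal to zero.

\begin{center}
Step 4: Exchanging alternating paths
\end{center}

To \emph{exchange} a $(j,i)$-alternating path from $v$ to $v'$ is to move its edges in $G_j$ to $G_i$ and its edges in $G_i$ to $G_j$. Every edge of $G_j$ still crosses $j$ afterwards, and likewise for $i$. The excesses $\ex_j(v)$ and $\ex_i(v')$ decrease by $1$, the excesses $\ex_i(v)$ and $\ex_j(v')$ increase by $1$, and no other excess changes. The ends $v$ and $v'$ have the same sign at $j$ and the same sign at $i$. So S3.1 is preserved whenever they lie in the same class. No edge will be moved twice, and therefore S3.3 and S3.4 remain usable for the edges that have not yet been moved.

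\medskip
\noindent\emph{Clearing the excesses on $X$.} Suppose that some $v\in X$ has a nonzero excess. Then $v$ lies in an ordinary class $C$, and there are $j$ and $i$ with $\ex_j(v)>0>\ex_i(v)$. We exchange a $(j,i)$-alternating path $vwv'$ with $w\in N^*(v)$ and $v'\in C\setminus X$. We require that its edges have not been moved, and that $v'$ has been the last vertex of fewer than $\lfloor n^{1/2}\rfloor$ earlier paths. We repeat this until all excesses on $X$ vanish.

Such a path always exists. Edges at $v$ are moved only by paths that start at $v$. By S3.2, at most $r/m^{6.2}$ of them have left $G_j$, so S3.3 provides a suitable edge $vw$. The vertex $w$ has been the middle vertex of at most $|X|$ paths, so at most $2|X|+n^{1/2}$ edges at $w$ have been moved. There are at most $|X|n$ paths altogether, so at most $2|X|n^{1/2}$ vertices are barred from the role of $v'$. Both numbers are much smaller than $r/m^{6.1}$. Hence S3.3, applied to the fan from $w$ to $C\setminus X$ with $i$ and $j$ interchanged, provides a suitable edge $wv'$.

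When this is finished, at most $2n^{1.11}$ edges have been moved, and at most $n^{0.6}$ of them are at any one vertex outside $X$. All excesses are at most $2n^{0.975}$ in absolute value.

\medskip
\noindent\emph{Planning the other exchanges.} A \emph{request} is a quadruple $(j,i,v,v')$ as in P5. Its effect on the excesses is that of exchanging a $(j,i)$-alternating path from $v$ to $v'$. We first list requests whose combined effect makes every excess zero, and only afterwards look for the paths.

Fix an ordinary class $C$. For $j\in[2,t]$ and a sign $\tau$, let
$$\alpha(j,\tau)=\sum\bigl\{\ex_j(v):v\in C,\ \sigma_1(v)=+,\ \sigma_j(v)=\tau\bigr\}.$$
Since $\sum_{j\ge2}\ex_j(v)=-\ex_1(v)$, condition S3.1 for the index $1$ shows that the numbers $\alpha(j,\tau)$ add up to zero. Their absolute values add up to at most $2tn^{1.975}$.

Let $j,i\in[2,t]$ be distinct, and let $\tau,\tau'$ be signs. By P6, there are at least $n/(100m^2)$ choices for each of two vertices $v,v'\in C\setminus X$ with
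$$(\sigma_1,\sigma_j,\sigma_i)(v)=(+,\tau,\tau')\qquad\text{and}\qquad(\sigma_1,\sigma_j,\sigma_i)(v')=(-,\tau,\tau').$$
The request $(j,i,v,v')$ moves one unit from $\alpha(j,\tau)$ to $\alpha(i,\tau')$ and changes no other of these numbers. A unit can be moved between $\alpha(j,+)$ and $\alpha(j,-)$ by two requests, passing through another index. So at most $2tn^{1.975}$ requests make all $\alpha(j,\tau)$ zero. For $v$ and $v'$ we always take eligible vertices that have been used least often. Then each vertex occurs in at most $400tm^2n^{0.975}+1\le m^{115}n^{0.975}$ of these requests. After them, every excess is at most $2m^{115}n^{0.975}$ in absolute value.

Now fix $j\in[2,t]$, and divide $C\setminus X$ into four parts according to the values of $\sigma_1$ and $\sigma_j$. The function $\ex_j$ has sum zero on the two parts with $\sigma_1=+$, and by S3.1 also on the other two. Within each part, we repeatedly add a request $(j,1,v,v')$ with $\ex_j(v)>0>\ex_j(v')$ until $\ex_j$ vanishes. These requests affect only $\ex_j$ and $\ex_1$. Once this has been done for all $j\in[2,t]$, the function $\ex_1$ vanishes on $C$ as well, because the excesses at each vertex add up to zero.

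We do this for every ordinary class. Each vertex then occurs in at most $(2t+1)m^{115}n^{0.975}\le n^{0.978}$ requests, so there are at most $n^{1.978}$ requests.

\medskip
\noindent\emph{Finding the paths.} We treat the requests one at a time. Call a vertex \emph{full} if it has been an inner vertex of at least $n^{0.989}$ of the paths of length $8$ exchanged so far. For a request $(j,i,v,v')$, we exchange one of the paths given by S3.4 that has no moved edge and no full inner vertex.

To see that there is one, note that at any time at most $7n^{0.989}$ vertices are full and at most $9n^{1.978}$ edges have been moved. Each of $v$ and $v'$ is incident with at most
$$n^{0.6}+n^{0.978}+2(n^{0.989}+1)\le3n^{0.989}$$
moved edges. The number of excluded paths is therefore at most
$$7n^{0.989}\cdot7n^6+2\cdot3n^{0.989}\cdot n^6+9n^{1.978}\cdot12n^5<n^{6.99}.$$
So every request can be carried out.

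\medskip
All excesses are now zero, and $G_1,\ldots,G_t$ are $r$-regular bipartite graphs that decompose $G'$. Together with the $D$ perfect matchings set aside in Step 1, they decompose $G$ into
$$D+t\le2n/m^{19}+2m^{112}\le n/m=n^{1-\ve}$$
regular bipartite graphs. \qed

\end{document}
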